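\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{indentfirst}
\usepackage{amsmath}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Proposition}[theoremalph]{Proposition}
\newtheorem{Corollary}[theoremalph]{Corollary}
\newtheorem{Lemma}{Lemma}[section]

\begin{document}

\title{Dominated homoclinic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $C^1$ generic diffeomorphisms, if a homoclinic class has a dominated splitting $E\oplus F$, then either $E$ is uniformly contracted or the class contains a periodic point whose stable dimension is smaller than $\dim E$.
\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed Riemannian manifold and ${\rm Diff}^1(M)$ is the space of its $C^1$ diffeomorphisms. Let $\Lambda$ be a compact invariant set of $f\in{\rm Diff}^1(M)$. An invariant subbundle $E\subset T_\Lambda M$ is \emph{uniformly contracted} if $\|Df^N|_{E(x)}\|\le 1/2$ for some $N\ge1$ and all $x\in\Lambda$. It is \emph{uniformly expanded} if this holds for $f^{-1}$. An invariant splitting $T_\Lambda M=E\oplus F$ is \emph{dominated}, of index $\dim E$, if for some $N\ge 1$ and all $x\in\Lambda$,
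$$\|Df^N|_{E(x)}\|\cdot\|Df^{-N}|_{F(f^N(x))}\|\le 1/2.$$
The set $\Lambda$ is \emph{hyperbolic} if it has such a splitting with $E$ uniformly contracted and $F$ uniformly expanded.

A statement holds \emph{for $C^1$ generic $f$} if it holds on a dense $G_\delta$ subset of ${\rm Diff}^1(M)$.

The \emph{index} of a hyperbolic periodic point $p$ is the dimension of its stable manifold, and $p_g$ is its continuation for $g$ near $f$. Two hyperbolic periodic orbits are \emph{homoclinically related} if the unstable manifold of each meets the stable manifold of the other transversally. The \emph{homoclinic class} $H(p)$ is the closure of the union of the orbits related to that of $p$.

A basic problem on homoclinic classes is to decide when a dominated splitting $E\oplus F$ is uniform. There is an obvious obstruction: $E$ is not uniformly contracted if the class contains a periodic point of index smaller than $\dim E$. For $C^1$ generic $f$, this was known to be the only obstruction in some cases.
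\begin{itemize}
\item If the class is isolated, Ma\~n\'e's ergodic closing lemma \cite{Man82} produces the periodic point. In general the orbit that it produces may lie outside the class.
\item If $\dim E=1$ and $F$ is one-dimensional or uniformly expanded, the $C^2$ distortion arguments of Pujals and Sambarino \cite{PS00,PS09} apply.
\item Far from homoclinic tangencies and heterodimensional cycles, Crovisier and Pujals \cite{CP15} treated quasi-attractors and extremal bundles.
\end{itemize}

We show that it is always the only obstruction. The heart of the paper is the following case, in which nothing is assumed about $F$.

\begin{Proposition}\label{Prop:center}
For $C^1$ generic $f$, let $H(p)$ have a dominated splitting $E^s\oplus E^c\oplus F$, where $E^s$ is uniformly contracted (possibly zero) and $\dim E^c=1$. If every periodic point of $H(p)$ has index larger than $\dim E^s$, then $E^c$ is uniformly contracted.
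\end{Proposition}

Yang and Gan \cite{YG09} proved that generic expansive homoclinic classes are hyperbolic. Other criteria for hyperbolicity, and descriptions of the classes where it fails, were obtained in \cite{BGY09,Cro11,CSY15,Wan18,CCGWY19}. We use two results from this line of work. Both hold for $C^1$ generic $f$.
\begin{itemize}
\item[(W)] (Wang \cite{Wan18}.) Let $H(p)$ have a dominated splitting $E\oplus F$, with $\dim E$ at most the index of $p$. If $E$ is not uniformly contracted, then $H(p)$ contains periodic orbits of index $\dim E$ whose largest Lyapunov exponent along $E$ is arbitrarily close to $0$.
\item[(B)] (Bonatti, Crovisier, D\'iaz and Gourmelon \cite{BCDG13}; see also \cite{CCGWY19}.) Let $H(p)$ contain periodic orbits of index $i\ge2$ whose largest negative exponent is arbitrarily close to $0$. If $H(p)$ has no dominated splitting of index $i-1$, then it contains a periodic point of index $i-1$.
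\end{itemize}
With Proposition \ref{Prop:center} they give our main result.

\begin{theoremalph}\label{Thm:main}
For $C^1$ generic $f$, let a homoclinic class $H(p)$ have a dominated splitting $E\oplus F$. Then $E$ is uniformly contracted if and only if every periodic point of $H(p)$ has index at least $\dim E$. Likewise, $F$ is uniformly expanded if and only if every periodic point of $H(p)$ has index at most $\dim E$.
\end{theoremalph}

\begin{proof}
Suppose that all indices are at least $\dim E$ and that $E$ is not uniformly contracted. By (W) and (B) there is a dominated splitting $E=E^s\oplus E^c$ with $\dim E^c=1$. The class has no periodic point of index $\dim E^s$, so (W) shows that $E^s$ is uniformly contracted. By Proposition \ref{Prop:center} so is $E^c$, a contradiction. The converse is clear, and the statement on $F$ follows by considering $f^{-1}$.
\end{proof}

\begin{Corollary}\label{Cor:main}
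For $C^1$ generic $f$ and every homoclinic class $H(p)$:
\begin{enumerate}
\item if $f$ is not a limit of diffeomorphisms with a homoclinic tangency, then $H(p)$ has a dominated splitting
$$E^s\oplus E^c_1\oplus\cdots\oplus E^c_k\oplus E^u$$
with $E^s$ uniformly contracted, $E^u$ uniformly expanded and $\dim E^c_j=1$, and the indices of its periodic points are exactly $\dim E^s,\dots,\dim E^s+k$;
\item if $H(p)$ has a dominated splitting $E\oplus F$ with $\dim E=1$ and $p$ is not a source, then $E$ is uniformly contracted;
\item $H(p)$ is hyperbolic if and only if all its periodic points have the same index and it has a dominated splitting of that index.
\end{enumerate}
\end{Corollary}

Items 2 and 3 are special cases of Theorem \ref{Thm:main}. For item 1, the indices in the class form an interval and the orbits of each index are dense in it \cite{ABCDW07}. Each index gives a dominated splitting \cite{Wen02}, and we apply Theorem \ref{Thm:main} to the smallest and the largest one. Item 1 completes the description of Crovisier, Sambarino and Yang \cite{CSY15}, where the two extreme indices were not known to occur.

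By item 3, a generic non-hyperbolic class with a dominated splitting of the index of $p$ contains two indices, hence a robust heterodimensional cycle \cite{BD08}. This is the dominated case of the local conjecture discussed in \cite[Section 1.2]{CCGWY19}. We prove nothing about classes without domination, or about aperiodic classes.

Proposition \ref{Prop:center} is proved by one perturbation that acts on the whole class. If $E^c$ is not uniformly contracted, the class is accumulated by strong stable discs that cannot be reached from $p$. Let $D$ be the distance to a backward invariant family of such discs. The norm $|v|/D$ on $E^c$ almost decreases under iteration, as the hyperbolic metric does in the Schwarz lemma. We make it decrease strictly by pushing points away from the discs. Gaps were widened by $C^1$ perturbations, for another purpose, in Moreira's work on regular Cantor sets \cite{Mor11}.

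\section{Proof of Proposition \ref{Prop:center}}

We first obtain the discs from generic properties. Then we define the function $D$, construct the perturbation, and estimate its central exponents.

\subsection{Generic properties}

For a hyperbolic periodic point $p$, let $X$ be the set of points that can be reached from $p$ by pseudo-orbits with arbitrarily small jumps. Let $Y$ be the set of points from which $p$ can be reached in this way. Both sets are compact and invariant, and $X\cap Y$ is the \emph{chain class} of $p$. By Conley's theory \cite{Con78}, $X$ has arbitrarily small open neighborhoods ${\cal A}$ with $f(\overline{\cal A})\subset{\cal A}$. Fix a countable base of $M$ that is closed under finite unions.

\begin{Lemma}\label{Lem:generic}
For $C^1$ generic $f$, every periodic point $p$ is hyperbolic and has the following properties.
\begin{enumerate}
\item $X\cap Y=H(p)$, and periodic orbits of $H(p)$ with the same index are homoclinically related.
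\item Let $U,V$ belong to the base. Suppose that $f$ is a limit of diffeomorphisms $g$ having a hyperbolic periodic orbit of index $j$ that is contained in $U$, meets $V$, and whose unstable manifold meets $W^s({\rm Orb}(p_g))$ transversally. Then $f$ has such an orbit.
\item Suppose that $f$ is a limit of diffeomorphisms $g$ for which the chain class of $p_g$ has a dominated splitting whose first bundle is uniformly contracted and has dimension $j$. Then the same is true for $f$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For item 1 see \cite{BC04,ABCDW07}. The conditions on $g$ in items 2 and 3 are open; for item 3, this is because the chain class varies upper semicontinuously. We now argue as in \cite[Lemma 2.1]{YG09}. All pairs $(f,p)$ with $p$ hyperbolic are covered by countably many local continuations $g\mapsto p_g$. This gives countably many open sets of diffeomorphisms, and we discard their boundaries.
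\end{proof}

From now on $f$ is generic, $H=H(p)$ satisfies the hypotheses of Proposition \ref{Prop:center}, and we assume that $E^c$ is \emph{not} uniformly contracted. By (W) and item 1, we may suppose that $p$ has index $\dim E^s+1$ and is related to periodic orbits whose exponent along $E^c$ is arbitrarily close to $0$. In particular $F\neq0$.

We use an adapted metric \cite{Gou07}. Thus there is $\lambda\in(0,1)$ such that, with $\sigma(x)=\|Df|_{E^c(x)}\|$,
$$\|Df|_{E^s(x)}\|\le\lambda\min(1,\sigma(x)),\qquad \|Df^{-1}|_{F(f(x))}\|\le\lambda/\sigma(x)\qquad(x\in H).$$
Extend the bundles continuously to a neighborhood of $H$. A point whose forward orbit stays close to $H$ has a local strong stable manifold of uniform size, which depends continuously on the point. We also fix a locally invariant family of central plaques over $H$ \cite{HPS77}.

The following \emph{crossing property} is a standard degree argument. Let $\gamma$ be a short arc tangent to a thin cone around $E^c$. Attach to its points a continuous family of discs tangent to a thin cone around one of the bundles $E^s$, $F$. Then their union meets every disc of a given radius tangent to a thin cone around the other bundle, provided that its center is close enough to the midpoint of $\gamma$. The intersection point is close to that midpoint.

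\begin{Lemma}\label{Lem:outside}
Every $x\in H$ is the limit of periodic points $o_n$ of index $\dim E^s$ such that $W^s(o_n)\cap X=\emptyset$ and the orbits of $o_n$ lie in arbitrarily small neighborhoods of $H$.
\end{Lemma}

\begin{proof}
Take $V\ni x$ and $U\supset H$ in the base. Consider a horseshoe in $H$ that meets $V$ and contains an orbit with central exponent close to $0$. It contains a periodic orbit related to $p$ that meets $V$ and spends almost all its time near the former orbit. So its central exponent is close to $0$ as well.

Multiply the derivative along this orbit, in the direction $E^c$, by a constant close to $1$ that makes the exponent positive. By the version of Franks' lemma in \cite{Gou16}, this is realized by a small perturbation that keeps a transverse intersection of $W^s({\rm Orb}(p))$ with the strong unstable manifold tangent to $F$.

By item 2 of Lemma \ref{Lem:generic}, $f$ itself has an orbit of index $\dim E^s$ that is contained in $U$, meets $V$ and lies in $Y$. Because of its index it is not in $H$, hence not in $X$. Since $X$ is closed and invariant, it misses the stable manifold of this orbit.
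\end{proof}

Note that $W^s(o_n)$ is the strong stable manifold of $o_n$. The next proof adapts arguments of \cite{PS00,Cro10,CSY15}.

\begin{Lemma}\label{Lem:arcs}
For every $r>0$ there is $r'>0$ such that, for each $x\in H$, the arc of radius $r'$ around $x$ in its central plaque is contained in $Y$, and its $n$-th iterate stays within $r$ of $f^n(x)$ for all $n\ge0$. Moreover $\int\log\sigma\,d\mu\le0$ for every invariant measure $\mu$ on $H$.
\end{Lemma}

\begin{proof}
We may assume that $r$ is small. Since $Y$ is closed, it is enough to treat transverse homoclinic points $x$ of the orbit of $p$. On a given side of $x$, take the largest arc of the plaque starting at $x$ all of whose forward iterates have length at most $r$. It lies in $W^s({\rm Orb}(p))$. By maximality, one of its iterates has length exactly $r$.

Suppose that these arcs can be arbitrarily short. Then their iterates of length $r$ accumulate on an arc $\gamma$ of length $r$, in the plaque of a point of $H$, whose backward iterates have length at most $r$. We have $\gamma\subset Y$. We also have $\gamma\subset X$, since its points are limits of iterates of points arbitrarily close to $H$. So $\gamma\subset H$.

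For every $n$, the derivative of $f^{-n}$ along $\gamma$ is at most $1$ at some point. Since $r$ is small, domination gives
$$\prod_{k=0}^{n-1}\|Df^{-1}|_{F(f^{-k}(y))}\|\le\lambda^{n/2}\qquad(y\in\gamma,\ n\ge1).$$
Hence the points of $\gamma$ carry a continuous family of unstable discs tangent to $F$, and these discs lie in $X$. Apply Lemma \ref{Lem:outside} to the midpoint of $\gamma$. By the crossing property $W^s(o_n)$ meets one of the discs, a contradiction.

If some measure had $\int\log\sigma\,d\mu>0$, there would be $x\in H$ and $a>0$ with $\prod_{k=1}^n\sigma(f^{-k}(x))\ge e^{an}$ for all $n$. The backward iterates of a small central arc at $x$ would then have lengths tending to $0$. This contradicts the first assertion.
\end{proof}

\subsection{The distance to unreachable discs}

Fix $c>0$ with $\lambda+300c<1$. We use three small parameters, chosen in the order $\varepsilon$, $A$, $\ell$, and we put $\tau=\sqrt A$. Each is small enough in terms of the previous ones; in particular $\tau\ll\varepsilon\ll c$. The letter $C$ and the symbol $O(\cdot)$ refer to constants that depend only on $f$ and $c$.

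Near $H$, choose a smooth unit vector field $e$, defined locally up to sign, that is $A$-close to $E^c$. Replace $\sigma$ by a smooth function $A$-close to it. When we compare a point with its image, the sign of $e$ is transported by $Df$. We write $z+te$ for the time $t$ of the flow of $e$ from $z$, and $\partial_e$ for the derivative along $e$.

Consider the cone of aperture $A^2$ around $E^s$. Choose an open neighborhood $U_0$ of $H$ and $\rho>0$ with the following properties. On the $10\rho$-neighborhood of $U_0$, the map $Df^{-1}$ sends the cone strictly into itself and expands its vectors uniformly. If the forward orbit of a point stays in $U_0$, its strong stable manifold of radius $3\rho$ is tangent to the cone.

An \emph{$s$-disc} is a closed $C^1$ disc of dimension $\dim E^s$ and radius $\rho$ that is tangent to this cone. If $E^s=0$, it is a point. Define
$$G_\infty=\{\hbox{centers in $U_0$ of $s$-discs disjoint from $X$}\},\qquad \Omega=U_0\setminus\overline{G_\infty}.$$
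We have $f^{-1}(G_\infty)\cap U_0\subset G_\infty$, so $f(\Omega)\cap U_0\subset\Omega$. By Lemma \ref{Lem:outside}, $H\subset\overline{G_\infty}$. The open set $\Omega$ may still accumulate on $H$, but it is short in the direction of $F$.

\begin{Lemma}\label{Lem:short}
For every $r_0>0$, a disc of dimension $\dim F$ and radius $r_0$, tangent to a thin cone around $F$ and centered close enough to $H$, is not contained in $\Omega$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem:arcs} and the crossing property, the disc contains a point $z\in Y$ whose forward orbit stays in $U_0$. The strong stable manifold of radius $\rho$ at $z$ is an $s$-disc contained in $Y$. If it misses $X$, then $z\in G_\infty$. Otherwise it contains a point $x\in X\cap Y=H$. Take $o_n\to x$ as in Lemma \ref{Lem:outside}. Their stable manifolds of radius $3\rho$ converge to the strong stable manifold of radius $3\rho$ at $x$. So they contain $s$-discs whose centers tend to $z$. In both cases $z\notin\Omega$.
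\end{proof}

Now fix $\ell$. Take an open neighborhood ${\cal A}$ of $X$ with $f(\overline{\cal A})\subset{\cal A}$, and let $G$ be the closure of the set of centers in $U_0$ of $s$-discs disjoint from ${\cal A}$. We choose ${\cal A}$ so small that every point of $G_\infty$ is within $A\ell$ of $G$. Note that $p\notin G$.

Let $U_\ell$ be a neighborhood of $H$ containing the chain class of $p_g$ for all $g$ that lie in a small fixed $C^1$ neighborhood of $f$ and are $\sqrt\ell$-close to $f$ in the $C^0$ distance. We can choose $U_\ell$ shrinking to $H$ as $\ell\to0$. Everything below takes place in the $\sqrt\ell$-neighborhood of $U_\ell$ and near its image.

For nearby points $z,q$, write $\exp_z^{-1}(q)=ye+v^s+v^F$ with $v^s\in E^s$ and $v^F\in F$. Put
$$\pi=A(|v^s|+|v^F|),\qquad d_A(z,q)=|y|+\pi,\qquad D(z)=\min_{q\in G}d_A(z,q).$$
Since $H\subset\overline{G_\infty}$, the function $D$ tends uniformly to $0$ with $\ell$ on our region. So at the scale $D/A$ we may treat $f$ as linear, and $e,\sigma,E^s,F$ as constant. The resulting relative errors tend to $0$ with $\ell$, and we absorb them in $O(A)$.

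\begin{Lemma}\label{Lem:distance}
\begin{enumerate}
\item Let $q\in G$ have coordinates $(y,\pi)$ at $f(z)$, with $d=|y|+\pi\le2D(f(z))$. Then some $q'\in G$ has coordinates $(y',\pi')$ at $z$ such that
$$|\sigma(z)y'-y|\le CAd,\qquad \sigma(z)\pi'\le\lambda\pi+CAd.$$
\item There is $m>0$ such that $D(f(z))\ge2m$ whenever $z\notin G$.
\item If $D(z)\ge4\ell$, then $\Omega$ contains the ball of radius $D(z)/C$ around $z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By taking limits, we may assume that $q$ is the center of an $s$-disc disjoint from ${\cal A}$. The preimage of this disc contains the $s$-discs centered at all its points near $f^{-1}(q)$, and it is disjoint from $f^{-1}({\cal A})\supset\overline{\cal A}$. Slide $f^{-1}(q)$ along the preimage until its $E^s$-coordinate at $z$ vanishes. The distance travelled is at most $Cd/A$, so the other coordinates change by at most $CAd$. The $F$-coordinate is controlled by domination. This proves item 1.

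The preimage disc is at a definite distance from ${\cal A}$, is tangent to a strictly smaller cone, and has radius definitely larger than $\rho$. Translating it slightly in a chart shows that $G$ contains a ball of uniform radius around $f^{-1}(q)$. This proves item 2. Item 3 follows from the choice of ${\cal A}$.
\end{proof}

Call $z\notin G$ \emph{$\kappa$-oblique} if some $q\in G$ satisfies $d_A(z,q)\le(1+\kappa)D(z)$ and $|y|\le\kappa D(z)$. By item 1 and the choice of $c$,
\begin{equation}\label{eq:natural}
\begin{array}{ll}
D(f(z))\ge(1-CA)\,\sigma(z)D(z)&\hbox{always},\\[1mm]
D(f(z))\ge(1+c)\,\sigma(z)D(z)&\hbox{if $f(z)$ is $100c$-oblique}.
\end{array}
\end{equation}

Suppose that $z$ is not $10c$-oblique. Let $a$ and $b$ be the infima of $d_A(z,q)$ over the points $q\in G$ with $y>10cD(z)$ and with $y<-10cD(z)$, respectively. No other point of $G$ is nearest to $z+te$ when $|t|\le2cD(z)$. So, in the linear approximation,
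\begin{equation}\label{eq:tent}
D(z+te)=\min(a-t,\;b+t)\qquad\hbox{for }|t|\le2cD(z).
\end{equation}
This function has at most one corner, at $t_0=(a-b)/2$. On neighboring $e$-lines it has the same form.

Average $D$ at the scale $AD$, and glue the averages by a partition of unity at the scale $D$. This gives a smooth function $\bar D=(1+O(A))D$ outside $G$. It satisfies $|\partial_e\bar D|\le1+CA$, and $d\bar D=O(A)$ on $E^s\oplus F$. In the situation of \eqref{eq:tent}, we have $\partial_e\bar D=\pm1+O(A)$ at distance more than $CAD$ from the corner. Define
$$u=\log\bar D,\qquad w(z)=\frac{\bar D(z+c\bar D(z)e)-\bar D(z-c\bar D(z)e)}{2c\bar D(z)}.$$
The function $w$ changes sign with $e$. It satisfies $|dw|\le C/D$, and $dw=O(A)/D$ on $E^s\oplus F$.

\begin{Lemma}\label{Lem:slope}
Let $z$ be a point that is not $10c$-oblique.
\begin{enumerate}
\item If $|w(z)|\le3/4$, then $\partial_ew(z)\le-1/(2cD(z))$.
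\item If $w(z)\ge1/8$, then $a\ge(1+c/5)D(z)$, and $\partial_e\bar D=1+O(A)$ at $z+te$ for $|t|\le cD(z)/10$. The symmetric statement holds if $w(z)\le-1/8$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:tent}, $w(z)$ is, up to $O(A)$, the number $t_0/(cD(z))$ truncated to $[-1,1]$. This gives item 2. If $|w|\le3/4$, the slopes of $\bar D$ at the two points in the definition of $w$ are $-1$ and $1$, up to $O(A)$. Differentiating, we get $\bar D\,\partial_ew=-1/c-w\,\partial_e\bar D+O(A)$, which gives item 1.
\end{proof}

\subsection{The perturbation}

Choose smooth cutoff functions $\kappa_1,\kappa_2$ with values in $[0,1]$ and $|d\kappa_i|\le C/D$ as follows. The function $\kappa_2$ equals $1$ near $\{z\in U_\ell:m\le D(z)\le\sqrt\ell\}$. The function $\kappa_1$ equals $1$ near the support of $\kappa_2$. It is supported in the part of the $\sqrt\ell$-neighborhood of $U_\ell$ where $m/10\le D\le10\sqrt\ell$.

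\medskip
\noindent{\bf First step: pushing away from $G$.}
Let $\psi:\mathbb R\to[-1,1]$ be smooth, odd and nondecreasing, equal to the identity on $[-1/2,1/2]$ and constant on $[3/4,\infty)$. We write $\psi,\psi'$ for $\psi(w),\psi'(w)$. Put
$$\varphi=\varepsilon\kappa_1\bar D\,\psi,\qquad h(z)=z+\varphi(z)e,\qquad f_1=f\circ h.$$
The map $h$ does not depend on the sign of $e$. It is a diffeomorphism $C\varepsilon$-close to the identity in the $C^1$ topology, and $Dh(e)=(1+\partial_e\varphi)e$.

Up to $O(A)$, the logarithm of the expansion of $e$ by $f_1$, in the norm $|v|/\bar D$, is $S=S_1+S_2$, where
$$S_1=\log(1+\partial_e\varphi)+u-u\circ h,\qquad S_2=\log\sigma+u\circ h-u\circ f_1.$$
We always have $S_1\le C\varepsilon$. By \eqref{eq:natural},
\begin{equation}\label{eq:S2}
S_2\le CA,\qquad\hbox{and}\qquad S_2(z)\le-c/2\quad\hbox{if $f_1(z)$ is $100c$-oblique}.
\end{equation}

Suppose that $\kappa_1=1$ near $z$ and that $z$ is not $10c$-oblique. If $|w|\ge1/8$, Lemma \ref{Lem:slope} gives
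\begin{equation}\label{eq:linear}
\begin{array}{c}
u\circ h-u=\log(1+\varepsilon|\psi|)+O(A),\\[1mm]
\partial_e\varphi=\varepsilon|\psi|+\varepsilon\bar D\psi'\partial_ew+O(A),\qquad \psi'\partial_ew\le0.
\end{array}
\end{equation}
If $|w|\le1/2$, it gives $\partial_e\varphi\le\varepsilon-\varepsilon/(3c)$, while $u-u\circ h\le2\varepsilon$. So at such a point
\begin{equation}\label{eq:S1}
S_1\le CA,\qquad\hbox{and}\qquad S_1\le-\varepsilon\quad\hbox{if }|w|\le1/2.
\end{equation}

\medskip
\noindent{\bf Second step: removing the errors.}
An orbit may stay for a very long time where $S$ is only known to be at most $CA$. There we will prescribe the value of $u$ at the image point exactly.

Take a smooth function $\chi_0$ with values in $[0,1]$ and $|d\chi_0|\le C/D$ such that:
\begin{itemize}
\item $\chi_0=0$ near every point that is $10c$-oblique or has $|w|\le1/8$;
\item $\chi_0=1$ near every point that is not $50c$-oblique and has $|w|\ge1/4$.
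\end{itemize}
This is possible because the two sets are at distance at least $D/C$ from each other. Put $\chi=\kappa_2\cdot\chi_0\cdot(\chi_0\circ f_1)$. Near the support of $\chi$, define
$$\Theta=u+\log\sigma+\log(1+\varepsilon|\psi|)+\tau-\sqrt{\bar D},\qquad \Delta=\Theta-u\circ f_1.$$
By \eqref{eq:S2} and \eqref{eq:linear},
\begin{equation}\label{eq:Delta}
\Delta\le\tau+CA,\qquad S\le\Delta-\tau+CA.
\end{equation}

Let $\beta$ be a smooth function that vanishes on $(-\infty,0]$, with $0\le\beta'\le1$ and $\beta'=1$ on $[\tau/2,\infty)$. Then $0\le\beta(\Delta)\le2\tau$. We define $g(z)$ as the point near $f_1(z)$, on the $e$-line through it, for which
\begin{equation}\label{eq:g}
u(g(z))=u(f_1(z))+\chi(z)\,\beta(\Delta(z)).
\end{equation}
This makes sense by item 2 of Lemma \ref{Lem:slope}, applied at $f_1(z)$. Where $\chi\beta(\Delta)=0$ we set $g=f_1$.

\begin{Lemma}\label{Lem:small}
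$Dg=Df_1+O(\tau)$. Hence $g$ is a diffeomorphism that is $C\varepsilon$-close to $f$ in the $C^1$ topology and $\sqrt\ell$-close in the $C^0$ topology.
\end{Lemma}

\begin{proof}
We only need to consider points $z$ in the support of $\chi$ with $\Delta(z)\ge0$. There $0\le\Delta\le2\tau$, so
\begin{equation}\label{eq:ratio}
\bar D(f_1(z))=(1+O(\tau))\,\sigma(1+\varepsilon|\psi|)\bar D(z).
\end{equation}
Choose the sign of $e$ so that $w(z)>0$. We claim that $w(f_1(z))>0$. Otherwise, a nearest point of $G$ to $f_1(z)$ lies on the positive side of $f_1(z)$, with $y>10cD(f_1(z))$. Pull it back by item 1 of Lemma \ref{Lem:distance}. By \eqref{eq:ratio}, we get a point of $G$ on the positive side of $z$ at $d_A$-distance at most $(1+4\varepsilon)D(z)$. This contradicts $a\ge(1+c/5)D(z)$.

Thus $\partial_e\bar D=1+O(A)$ at both $z$ and $f_1(z)$. By \eqref{eq:linear} and \eqref{eq:ratio}, the two quantities $\bar D\,\partial_e\Theta$ and $\bar D\,\partial_e(u\circ f_1)$ are both equal to
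$$1+\frac{\varepsilon\bar D\psi'\partial_ew}{1+\varepsilon|\psi|}+O(\tau).$$
On $E^s\oplus F$, both $d\Theta$ and $d(u\circ f_1)$ are $O(A)/D$. So $d\Delta=O(\tau)/D$, and hence $d(\chi\beta(\Delta))=O(\tau)/D$.

Write $g(z)=f_1(z)+\zeta(z)e$. On the segment from $f_1(z)$ to $g(z)$, the form $d\bar D$ is $O(A)$-close to the coordinate $dy$. So differentiating $\bar D\circ g=\exp(\chi\beta(\Delta))\,\bar D\circ f_1$ gives $d\zeta=O(\tau)$.
\end{proof}

Let $\Lambda\subset U_\ell$ be the chain class of $p_g$. It has a dominated splitting $E^s_g\oplus E^c_g\oplus F_g$ close to that of $f$, and $E^s_g$ is uniformly contracted.

\begin{Lemma}\label{Lem:class}
On $\Lambda$ we have $D\ge m$, and $E^c_g$ is spanned by a vector $v=e+O(A)$.
\end{Lemma}

\begin{proof}
If $z\notin G$, then $h(z)\notin G$. So $D(g(z))\ge m$, by item 2 of Lemma \ref{Lem:distance}. We can join $f$ to $g$ through maps with the same property, by scaling first $\varphi$ and then $\chi\beta(\Delta)$. Along this path, the continuation of $p$ either lies in $G$ or has $D\ge m$. Since $p\notin G$, it follows that $p_g\notin G$. Pseudo-orbits in $\Lambda$ that start at $p_g$ and have small jumps cannot enter $G$. Therefore $\Lambda\cap G=\emptyset$, and $D\ge m$ on $\Lambda$ by invariance.

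Both perturbations move points along $e$-lines. So $Dg(e)$ is, up to $O(A)$, the multiple of $e$ by a factor $(1+O(\varepsilon))\sigma$. Let $\theta$ be the supremum over $\Lambda$ of the norm of the $E^s_g$-component of $e$. Domination gives $\theta\le\sqrt\lambda\,\theta+CA$, so $\theta=O(A)$. The same argument for $g^{-1}$ applies to the $F_g$-component.
\end{proof}

\subsection{The central exponents of the perturbation}

Normalize $v$ to have $e$-coordinate $1$, and write $Dg\,v(z)=\pm J(z)\,v(g(z))$ with $J>0$. Define on $\Lambda$
$$N=\begin{cases}|du(v)|&\hbox{if }|\partial_e\bar D|\ge1-\tau,\\ 1/\bar D&\hbox{otherwise,}\end{cases}
\qquad L=\log J+\log N\circ g-\log N.$$
Then $N=(1+O(\tau))/\bar D$. So $\log N$ is bounded, and
\begin{equation}\label{eq:L}
L=S+O(\tau)\le C\varepsilon.
\end{equation}

\begin{Lemma}\label{Lem:negative}
There is a measurable function $B$ on $\Lambda$, with $|B|\le1$, such that $L'=L+B\circ g-B$ is negative at every point where $D\le\sqrt\ell$.
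\end{Lemma}

\begin{proof}
Let $I_1$ be the indicator function of the set of $60c$-oblique points. Let $I_2$ be that of the remaining points with $|w|\le1/2$. Take $z\in\Lambda$ with $D(z)\le\sqrt\ell$.

Suppose first that $I_1$ and $I_2$ vanish at both $z$ and $g(z)$. The point $f_1(z)$ is within $C\tau D(g(z))$ of $g(z)$, so $\chi=1$ near $z$. Also $N=|du(v)|$ at $z$ and at $g(z)$. By \eqref{eq:g},
$$e^{L(z)}=\left|(1-\beta'(\Delta))\frac{d(u\circ f_1)(v)}{du(v)}+\beta'(\Delta)\frac{d\Theta(v)}{du(v)}\right|.$$
If $\beta'(\Delta)<1$, then $\Delta<\tau/2$. By \eqref{eq:Delta} and Lemma \ref{Lem:class}, the first quotient then has modulus at most $e^{S+CA}\le e^{-\tau/2+CA}<1$. With the sign of $e$ chosen so that $w>0$, the second quotient is
$$1-\frac{\sqrt{\bar D}}2+\frac{d\log\sigma(v)}{du(v)}+\frac{\varepsilon\psi'}{1+\varepsilon\psi}\cdot\frac{dw(v)}{du(v)}.$$
The third term is bounded by $\bar D$ times a constant independent of $\ell$, so it is negligible compared with the second. The last term lies in $[-C\varepsilon,0]$, by item 1 of Lemma \ref{Lem:slope}. So the second quotient lies in $(0,1)$, and $L(z)<0$.

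In general, \eqref{eq:S2}, \eqref{eq:S1} and \eqref{eq:L} give a constant $C_0$, depending only on $f$ and $c$, such that
$$L(z)\le-\frac c2I_1(g(z))-\varepsilon I_2(z)+C_0\varepsilon I_1(z)+C_0\tau.$$
Put $B=2C_0\varepsilon I_1-2C_0\tau I_2$. Then
\begin{align*}
L'(z)\le{}&-\Big(\frac c2-2C_0\varepsilon\Big)I_1(g(z))-(\varepsilon-2C_0\tau)I_2(z)\\
&-C_0\varepsilon I_1(z)-2C_0\tau I_2(g(z))+C_0\tau.
\end{align*}
This is negative as soon as one of the four indicators equals $1$. If they all vanish, then $L'(z)=L(z)<0$.
\end{proof}

It remains to control the orbits that visit the region $D>\sqrt\ell$. For an orbit $z_k=g^k(z_0)$ in $\Lambda$, put $J(j,n)=\prod_{k=j}^{n-1}J(z_k)$.

\begin{Lemma}\label{Lem:excursion}
If $D(z_k)\ge4\ell$ for $1\le k<n$, then $J(0,n)\le C\lambda^{n/2}/\ell$.
\end{Lemma}

\begin{proof}
Fix a small $r_0\le1$, depending on $A$ and $U_0$ but not on $\ell$. For $1\le k<n$ we construct discs ${\cal D}_k\subset\Omega$ of dimension $\dim F$, centered at $z_k$ and tangent to a cone of aperture $C\varepsilon$ around $F$. Let $R_k$ denote their radii. Item 3 of Lemma \ref{Lem:distance} provides ${\cal D}_1$, with $R_1=\ell/C$.

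The disc $f({\cal D}_k)$ lies in $\Omega$ and passes through $f(z_k)$. This point is within $C\varepsilon D(z_k)$ of $z_{k+1}$, and $D(z_{k+1})\ge D(z_k)/C$. So there is a diffeomorphism, $C\varepsilon$-close to the identity in the $C^1$ topology, that sends $f(z_k)$ to $z_{k+1}$ and is supported in the ball of $\Omega$ around $z_{k+1}$ given by the same item. Apply it to $f({\cal D}_k)$. By domination the cone is preserved, and we obtain ${\cal D}_{k+1}$ with
$$R_{k+1}\ge\min\big(r_0,\;\lambda^{-1}e^{-C\varepsilon}J(z_k)R_k\big).$$
For small $\ell$, Lemma \ref{Lem:short} shows that no $R_k$ reaches $r_0$. The estimate follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{Prop:center}]
Let $\mu$ be an ergodic measure of $g$ on $\Lambda$. We show that its central exponent $\int\log J\,d\mu=\int L'\,d\mu$ is negative. Let $Z=\{z\in\Lambda:D(z)<4\ell\}$. If $\mu(Z)=0$, this follows from Lemma \ref{Lem:excursion}. Otherwise, by Kac's formula, it suffices to prove that
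$$\sum_{k=0}^{n-1}L'(z_k)<0$$
whenever $z_0\in Z$ and $n$ is its first return time to $Z$.

If $D(z_k)\le\sqrt\ell$ for all $k<n$, this is Lemma \ref{Lem:negative}. So assume that $D(z_j)>\sqrt\ell$ for some $0<j<n$. We have $D(z_0)<4\ell$ and $D(z_n)\ge D(z_{n-1})/C\ge4\ell/C$. Hence the sum is at most $\log J(0,n)+C$.

If $n\ge4\log\ell/\log\lambda$, Lemma \ref{Lem:excursion} gives $J(0,n)\le C\ell$, and the sum is negative.

Suppose that $n<4\log\ell/\log\lambda$. By the last assertion of Lemma \ref{Lem:arcs}, the averages of $\log\|Df|_{E^c}\|$ over orbit segments in $H$ of some fixed length are less than $\varepsilon$. The orbits in $\Lambda$ are pseudo-orbits of $f$ close to $H$, with jumps tending to $0$ with $\ell$. So there is a constant $K$, independent of $\ell$, such that
$$J(0,j)\le Ke^{C\varepsilon n}.$$
On the other hand, \eqref{eq:L} gives
$$J(j,n)\le Ce^{C\varepsilon n}\,\frac{D(z_n)}{D(z_j)}\le Ce^{C\varepsilon n}\sqrt\ell.$$
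Therefore $J(0,n)\le CK\ell^{1/2-C\varepsilon}$. Since $\varepsilon$ is small, the sum is again negative for small $\ell$.

Thus every invariant measure on $\Lambda$ has a negative exponent along the line bundle $E^c_g$. Hence $E^c_g$ is uniformly contracted, and so is $E^s_g\oplus E^c_g$. The diffeomorphism $g$ is $C\varepsilon$-close to $f$, and $\varepsilon$ is arbitrarily small. By item 3 of Lemma \ref{Lem:generic}, $H$ has a dominated splitting whose first bundle is uniformly contracted and has dimension $\dim E^s+1$. A dominated splitting of a given index is unique, so this bundle is $E^s\oplus E^c$. This contradicts the assumption that $E^c$ is not uniformly contracted.
\end{proof}

\end{document}
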